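\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Uniqueness of Conformally Compact Einstein Metrics]{On Uniqueness of Non-positively Curved Conformally Compact Einstein Metrics with Arbitrary Conformal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conformal class on $S^n$, $n\geq 3$, is the conformal infinity of at most one non-positively curved conformally compact Einstein manifold. We assume no symmetry, no closeness to the round class and no sign of the Yamabe constant. The reason is that such a metric has strictly smaller renormalized volume than every other spin Einstein filling. If $n=3$ and the metric is also self-dual, it is the only conformally compact Einstein metric on the $4$-ball with its conformal infinity, among metrics of arbitrary curvature. This applies to Pedersen's filling of the Berger metric $\lambda_1\sigma_1^2+\lambda_2(\sigma_2^2+\sigma_3^2)$ for all $\lambda_1/\lambda_2\geq 1/2$.
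\end{abstract}

\maketitle

\section{Introduction}

A basic question about conformally compact Einstein manifolds (see Definition \ref{defn_cce}) is to what extent the conformal infinity determines the metric. In this paper we answer it for metrics of non-positive sectional curvature whose conformal infinity is a sphere.

Graham and Lee \cite{GL} filled in the conformal classes near the round class on $S^n$. Biquard \cite{Bi1} and Lee \cite{Lee} extended the perturbation argument to other background metrics, including all non-positively curved ones. The uniqueness obtained in this way is local. Global uniqueness is known for the round class \cite{AD,Q,DJ,LQS} and, by compactness arguments, for classes close to it \cite{CGQ,CGJQ}; see also \cite{CG}. In general it fails \cite{HP}. Without a topological restriction it fails even in non-positive curvature, since a flat $3$-torus has infinitely many such fillings \cite{An2}.

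Away from the round class, uniqueness has been studied under symmetry. Pedersen \cite{Pe} and Hitchin \cite{Hi1} found self-dual fillings of left invariant metrics on $S^3$. G. Li \cite{Li1} proved that a Berger metric with $\frac14<\frac{\lambda_1}{\lambda_2}<4$ has at most one non-positively curved filling on the ball, and he treated further homogeneous metrics in \cite{Li2}. Following X. Wang \cite{Wa}, he extends the boundary Killing fields to the interior and reduces the problem to ordinary differential equations. Without the curvature assumption Killing fields need not extend, as Delay \cite{De} has shown. Our main theorem removes from Li's result the symmetry, the restriction on the parameters and the restriction on the dimension.

\begin{thm}\label{thm_unique}
Let $\hat g$ be any smooth metric on $S^n$, $n\geq3$. Any two non-positively curved conformally compact Einstein manifolds with conformal infinity $(S^n,[\hat g])$ are isometric, by an isometry which induces the identity on $S^n$. In particular, every conformal transformation of $(S^n,[\hat g])$ extends to an isometry of such a manifold.
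\end{thm}

This follows from a variational characterization, in which only one of the two metrics is subject to a curvature condition. For two fillings $g,g_0$ of $[\hat g]$, the difference of the renormalized volumes is
\begin{equation}\label{eq_relvol}
\mathcal V(g)-\mathcal V(g_0)=\lim_{\varepsilon\to0}\big(\Vol_g\{\rho>\varepsilon\}-\Vol_{g_0}\{\rho>\varepsilon\}\big),
\end{equation}
where $\rho$ denotes, on each manifold, the geodesic defining function of $\hat g$.

\begin{thm}\label{thm_volume}
Let $(N,g_0)$ and $(M,g)$ be conformally compact Einstein manifolds with the same conformal infinity $(S^n,[\hat g])$, $n\geq3$. Assume that $g_0$ is non-positively curved and that $M$ is spin. Then
\[
\mathcal V(g)\geq \mathcal V(g_0).
\]
Equality holds only if there is an isometry from $(N,g_0)$ to $(M,g)$ which induces the identity on $S^n$.
\end{thm}

Volume comparison theorems of this type are known in dimension three \cite{BC,DKM,Mc}, and in higher dimensions for metrics close to a stable Einstein metric \cite{HJS,DKM}. In dimension four, the Gauss--Bonnet and signature formulas give the reverse inequality when $g_0$ is self-dual. As in the closed case \cite{BCG,LeB}, the two inequalities together imply uniqueness with no curvature assumption on the competitor.

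\begin{thm}\label{thm_selfdual}
In Theorem \ref{thm_volume} let $n=3$, and assume also that $W^+(g_0)=0$ for one orientation of $N$. Orient $M$ compatibly. Then either $(M,g)$ is isometric to $(N,g_0)$, or $2\chi(M)+3\sign(M)>2$. Hence $g_0$ is, up to isometry, the only conformally compact Einstein metric on the $4$-ball with conformal infinity $[\hat g]$. This applies to Pedersen's filling of $\hat g=\lambda_1\sigma_1^2+\lambda_2(\sigma_2^2+\sigma_3^2)$ whenever $\frac{\lambda_1}{\lambda_2}\geq\frac12$.
\end{thm}

For $\frac{\lambda_1}{\lambda_2}<\frac12$ Pedersen's metric has some positive sectional curvature, and we do not decide whether it is the only filling on the ball. Nor do we treat non-spin $M$ in Theorem \ref{thm_volume}.

We now describe the proof. Given a map $f:M\to N$ and a point $y\in N$, the Dirac operator of $M$ with the Clifford potential $t\log_yf$ has a zero mode $\psi_y$. In Section \ref{sec_modes} we use a fixed point theorem to choose $f$ so that $f(x)$ is essentially the center of gravity of the measure $|\psi_y(x)|^2dy$. When the Lichnerowicz formula is summed over $y$, the terms of order $t$ then cancel. What is left compares the scalar curvature of $M$ with a non-negative term coming from the sectional curvature of $N$. In Section \ref{sec_limit} we let $t\to\infty$ and estimate this term from below by the density $\int|\psi_y(x)|^2dy$, using the Einstein condition on $N$. This leads to a volume comparison in Section \ref{sec_comparison}. In Section \ref{sec_unique} we vary the conformal infinity to show that equality forces the non-local terms of the two metrics to agree, and we conclude by unique continuation \cite{Bi2}.

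The use of $\log_y$ in index theory goes back to Gromov and Lawson \cite{GrLa}, and localization by a large potential to Witten \cite{Wi}. The use of centers of gravity to compare volumes is due to Besson, Courtois and Gallot \cite{BCG}.

\section{Zero Modes and Their Center of Gravity}\label{sec_modes}

Put $m=n+1$. In Sections \ref{sec_modes}--\ref{sec_comparison}, $(N^m,h)$ is a Hadamard manifold whose curvature tensor and all its covariant derivatives are bounded. We assume that $(M^m,g)$ is a complete connected spin manifold, and that $M$ and $N$ are isometric outside compact sets.

Fix $o\in N$, and let $r=d(o,\cdot)$ and $B_\ell=\{r\leq\ell\}$. Composing the given isometry with $\log_o=\exp_o^{-1}$, cutting off, and applying $\exp_o$, we get a smooth proper map $f_0:M\to N$ which is an isometry from $f_0^{-1}(N\setminus B_{r_0})$ onto $N\setminus B_{r_0}$ for some $r_0$. We also write $r$ for $r\circ f_0$, and put $M_\ell=f_0^{-1}(B_\ell)$. Volumes are denoted by $|\cdot|$. Linear maps carry the Hilbert--Schmidt inner product, and $\|\cdot\|$ is the operator norm.

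For $p,q\in N$, let $H(p,q)$ be the Hessian of $\frac12d(\cdot,q)^2$ at $p$. Then the covariant derivative of $\log_pq$ in $p$ is $-H(p,q)$. Let $J(p,q):T_qN\to T_pN$ be its derivative in $q$. With $d=d(p,q)$, the comparison theorems and the Gauss lemma give
\begin{equation}\label{eq_HJ}
\begin{gathered}
1\leq H(p,q)\leq 1+C\min(d,d^2),\qquad \|J(p,q)\|\leq1,\\
J(p,q)^*=J(q,p),\qquad J(p,q)\log_qp=-\log_pq.
\end{gathered}
\end{equation}
Adding the comparison laws of cosines at two vertices of a triangle, we get
\begin{equation}\label{eq_cos}
\la\log_pq,\log_pq'\ra+\la\log_qp,\log_qq'\ra\geq d(p,q)^2.
\end{equation}
For symmetric endomorphisms $A,A'$ of $T_pN$ define
\[
\K_p(A,A')=-\sum R_{ijkl}A_{ik}A'_{jl},
\]
where $R_{ijij}$ are the sectional curvatures of $h$. This form is non-negative when $A,A'\geq0$, so it is monotone on such pairs. For a unit vector $e\in T_pN$ and $v=\log_pq$, the expansion of Jacobi fields gives
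\begin{equation}\label{eq_jacobi}
\la H(p,q)e,e\ra-|J(q,p)e|=\Big(\frac13+\frac16\Big)\K_p(e\otimes e,v\otimes v)+O(|v|^3).
\end{equation}
The left hand side is always non-negative.

On $\Lambda^*\R^m$ we have the anticommuting Clifford actions $c(v)=v\wedge-\iota_v$ and $\hat c(v)=v\wedge+\iota_v$. Let $\mathbb S\to M$ be the $\mathbb Z_2$-graded bundle associated with the spin structure and the action $c$, and let $D$ be its Dirac operator. Then $D^2=\nabla^*\nabla+\frac14R_g$, where $R_g$ is the scalar curvature. The $\hat c(e)$, $e\in\R^m$, are parallel symmetric odd endomorphisms of $\mathbb S$ which anticommute with $D$. For $y\in N$ we identify $T_yN$ with $\R^m$ isometrically. Given $t>0$ and $f:M\to N$, put
\[
D_{f,y}=D+t\,\hat c(\Phi),\qquad \Phi=\log_yf.
\]
If $f$ is smooth, then
\begin{equation}\label{eq_square}
D_{f,y}^2=\nabla^*\nabla+\tfrac14R_g+t^2|\Phi|^2+t\sum_ic(e_i)\hat c(d\Phi(e_i)).
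\end{equation}

\begin{lem}\label{lem_index}
Let $f$ be continuous with $\sup d(f,f_0)<\infty$. Then $D_{f,y}$ is self-adjoint on the domain $\{\psi\in H^1:r\psi\in L^2\}$. It has compact resolvent and non-zero kernel.
\end{lem}

\begin{proof}
For $f=f_0$, the map $\Phi$ is proper, has bounded differential, and has degree $\pm1$. The statements about the domain and the resolvent follow from completeness and \eqref{eq_square}. By the index theorem for Callias type operators (see \cite{Bu}), the graded index is $\pm\deg\Phi$. One also sees this by Witten's localization \cite{Wi}: perturb $\Phi$ on a compact set to make its zeros non-degenerate, and let $t\to\infty$. Up to an overall sign, each zero then contributes the sign of $\det d\Phi$. For general $f$, the operator is a bounded symmetric odd perturbation of $D_{f_0,y}$.
\end{proof}

Fix $\ell>r_0+1$ and a smooth function $\eta>0$ on $M$. We require that $\eta$ equals a constant $\eta_0$ on $M_{r_0+1}$, grows exponentially in $r$, and satisfies $|\nabla\eta|\leq C\eta$. For $t\geq1$, divide $B_\ell$ into finitely many sets of positive volume and of diameter at most $1/t$. Choose a point $y$ in each set, and let $a_y$ be the volume of the set. Sums over $y$ run over these points. We allow zero modes to take values in a finite direct sum of copies of $\mathbb S$.

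\begin{prop}\label{prop_fixed}
There are a smooth map $f:M\to N$ with $d(f,f_0)\to0$ at infinity, and zero modes $\psi_y$ of $D_{f,y}$ with $\int_M|\psi_y|^2=1$, such that
\begin{equation}\label{eq_bar}
t\sum_ya_y|\psi_y|^2\log_fy+\eta\log_ff_0=0\quad\text{on }M.
\end{equation}
Moreover, $|\psi_y|$ grows at most polynomially in $r$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of functions $u\geq0$ on $M$ whose $C^{1/2}$ norm on the unit ball about each point $x$ is at most $C_*(1+r(x))^{m+1}$. The constant $C_*$ is chosen below. This set is compact and convex in the Fr\'echet space $C(M)$. For a family $\mathbf u=(u_y)$ in $\mathcal C$, let $f_{\mathbf u}(x)$ be the minimum point of the strictly convex function
\[
p\longmapsto t\sum_ya_yu_y(x)\,d(p,y)^2+\eta(x)\,d(p,f_0(x))^2.
\]
Since balls are convex, $r(f_{\mathbf u}(x))\leq\max(\ell,r(x))$. At the minimum point we have $\eta\,d(f_{\mathbf u},f_0)\leq t\sum a_yu_yd(f_{\mathbf u},y)$. Hence $d(f_{\mathbf u},f_0)\to0$ at infinity uniformly in $\mathbf u$, and $f_{\mathbf u}$ depends continuously on $\mathbf u$ in the uniform topology.

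A zero mode of $D_{f_{\mathbf u},y}$ satisfies $|D\psi|\leq t(2\ell+r)|\psi|$. Elliptic estimates on balls of radius comparable to $(1+r)^{-1}$ show that $|\psi|^2\in\mathcal C$ whenever $\int|\psi|^2=1$, provided that $C_*$ is large in terms of $t$, $\ell$ and $M$ only.

Let $\mathcal T(\mathbf u)$ be the set of families $(|\psi_y|^2)$, where $\psi_y$ is a normalized zero mode of $D_{f_{\mathbf u},y}$. It is non-empty by Lemma \ref{lem_index}, and it is convex because we allow direct sums. The number of summands can be taken to be the dimension of the kernel. This dimension is bounded uniformly in $\mathbf u$, since the operators are uniformly bounded perturbations of one operator with compact resolvent. For the same reason, normalized zero modes form a precompact set in $L^2$. Therefore $\mathcal T$ has closed graph, and it has a fixed point by the Kakutani--Fan--Glicksberg theorem \cite{Gl}.

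At a fixed point \eqref{eq_bar} holds. By the implicit function theorem $f$ is as regular as the $\psi_y$, while the $\psi_y$ have one more derivative than $f$ in H\"older spaces. So all of them are smooth.
\end{proof}

From now on $f$ and $\psi_y$ are given by Proposition \ref{prop_fixed}. We write
\[
u_y=|\psi_y|^2,\qquad V_y=\log_fy,\qquad V_0=\log_ff_0,\qquad d_0=|V_0|,
\]
\[
\sigma=\sum_ya_yu_y,\qquad \mu=t\sum_ya_yu_y|V_y|^2.
\]
Note that $\int_M\sigma=|B_\ell|$. Let $df=SU$ be a measurable polar decomposition, with $U:T_xM\to T_fN$ an isometry and $S\geq0$. Define $P_y:T_xM\to T_yN$ by $\la P_yv,e\ra=\la\hat c(e)c(v)\psi_y,\psi_y\ra$, so that $\|P_y\|\leq u_y$. Finally put
\[
Z_y=\nabla\psi_y-t\,U^*V_y\otimes\psi_y,
\]
\[
G=t\sum_ya_y\big(u_y\la H(f,y),S\ra-\la P_y,J(y,f)df\ra\big).
\]
If $\lambda_i,e_i$ are the eigenvalues and unit eigenvectors of $S$, then
\begin{align}
G&\geq t\sum_ya_yu_y\sum_i\lambda_i\big(\la H(f,y)e_i,e_i\ra-|J(y,f)e_i|\big)\geq0,\label{eq_G1}\\
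G&\geq t\sum_ya_y\la u_yU-J(f,y)P_y,\,SU\ra.\label{eq_G2}
\end{align}
With $H_0=H(f,f_0)$ and $J_0=J(f,f_0)$, the derivative of \eqref{eq_bar} is
\begin{equation}\label{eq_dbar}
\begin{split}
\Big(t\sum_ya_yu_yH(f,y)+\eta H_0\Big)df={}&t\sum_ya_yV_y\otimes du_y\\
&+\eta J_0\,df_0+V_0\otimes d\eta.
\end{split}
\end{equation}
In particular $|df|\leq C+C(1+r)\eta^{-1}\sum a_y|du_y|$, with $C$ depending on $t$. Since $r\psi_y$ and $\nabla\psi_y$ are in $L^2$, and $(1+r)^2\sigma/\eta$ is bounded, it follows that $(1+r)|df|\sigma\in L^1$. Also $\eta d_0\in L^1$ by \eqref{eq_bar}. These facts justify the integrations by parts in the next lemma.

\begin{lem}\label{lem_two}
There is a constant $C$, depending only on $f_0$, such that
\begin{equation}\label{eq_I}
\int_M\Big(\sum_ya_y|Z_y|^2+G+\frac{R_g}4\sigma\Big)\leq\int_M\frac{|\nabla\eta|^2}{2\eta}d_0^2+C\eta_0\int_{M_{r_0+1}}(1+d_0).
\end{equation}
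Also, for every bounded smooth $w\geq0$ with bounded gradient,
\begin{equation}\label{eq_II}
2\int_Mw(\mu+\eta d_0^2)\leq\int_M\sum_ya_y\big\la P_y,d(w\log_yf_0)\big\ra.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq_square},
\[
\int_M\Big(|\nabla\psi_y|^2+t^2|V_y|^2u_y+\frac{R_g}4u_y\Big)=t\int_M\la P_y,J(y,f)df\ra.
\]
The first two terms of the integrand add up to $|Z_y|^2+t\la V_y,U\nabla u_y\ra$. Sum over $y$, and use the inner product of \eqref{eq_dbar} with $U$. We find that the left hand side of \eqref{eq_I} equals $-\int_MA$, where
\[
A=\eta\la H_0,S\ra-\eta\la U,J_0df_0\ra-\la V_0,U\nabla\eta\ra.
\]
Let $0\leq\chi\leq1$ vanish near $M_{r_0}$ and equal $1$ outside $M_{r_0+1}$. On its support we identify $M$ with $N$ by $f_0$. The vector field $X=\chi\eta\log_{f_0}f=-\chi\eta J_0^*V_0$ is integrable, and
\[
\dv X=\chi\eta\big(\la J_0,df\ra-\tr H(f_0,f)\big)-\la V_0,J_0\nabla(\chi\eta)\ra.
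\]
By \eqref{eq_HJ} we have $\la H_0,S\ra\geq\tr S\geq|\la J_0,df\ra|$. Hence $A-\dv X\geq-C\eta_0(1+d_0)$ on $M_{r_0+1}$. Outside this set we also use
\[
\tr H(f_0,f)-\la U,J_0\ra\geq m-\la U,J_0\ra\geq\tfrac12|U-J_0|^2,
\]
and obtain
\[
A-\dv X\geq\frac\eta2|U-J_0|^2-\la V_0,(U-J_0)\nabla\eta\ra\geq-\frac{|\nabla\eta|^2}{2\eta}d_0^2.
\]
Integrating against an exhausting sequence of cutoff functions proves \eqref{eq_I}.

For a constant vector $e\in T_yN$, the Dirac equation gives
\[
\dv(P_y^*e)=2\la\hat c(e)D\psi_y,\psi_y\ra=-2t\la e,\log_yf\ra u_y.
\]
So the right hand side of \eqref{eq_II} equals $2t\int w\sum a_yu_y\la\log_yf,\log_yf_0\ra$. By \eqref{eq_cos}, $\la\log_yf,\log_yf_0\ra\geq|V_y|^2-\la V_y,V_0\ra$. By \eqref{eq_bar}, $t\sum a_yu_y\la V_y,V_0\ra=-\eta d_0^2$. This proves \eqref{eq_II}.
\end{proof}

\section{The Limit of Large Potential}\label{sec_limit}

In this section $\ell$ and $\eta$ are fixed and $t\to\infty$. Let $k$ be a continuous function on $N$ with $|k|\leq1$, such that
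\begin{equation}\label{eq_k}
\K_p(A,A)\geq nm\,(1+k(p))(\det A)^{2/m}\quad\text{for all }p\in N,\ A\geq0.
\end{equation}
We will see in Lemma \ref{lem_alg} that one can take $k=0$ if $\Ric_h=-nh$. For $\Lambda\geq1$ write $\sigma_\Lambda=\min(\sigma,\Lambda)$.

\begin{prop}\label{prop_limit}
Fix $\Lambda\geq1$ and a bounded Lipschitz function $w\geq0$. As $t\to\infty$,
\begin{align}
4\int_MG&\geq nm\int_M\sum_ya_y(1+k(y))u_y\,\sigma_\Lambda^{2/m}-o(1),\label{eq_lowG}\\
2\int_Mw\mu&\geq m\int_Mw\,\sigma\,\sigma_\Lambda^{1/m}-o(1).\label{eq_lowmu}
\end{align}
\end{prop}

The idea is that, at the scale $t^{-1/2}$, the map $f$ is close to the gradient of a convex function. We start with the corresponding statement about convex functions. Let $\B_L\subset\R^m$ be the open ball of radius $L$.

\begin{lem}\label{lem_convex}
Given $K,\Lambda,\varepsilon>0$, there is $L$ with the following property. Let $v$ be smooth and convex on $\B_L$, with $\fint_{\B_L}\Delta v\leq2K$. Let $0<\alpha\leq\Lambda$, and let $\pi$ be a measure on $\B_L\times\R^m$ with first marginal $dx$ and second marginal at most $\alpha^{-1}dy$. Assume that $\int|y-\nabla v(x)|^2d\pi\leq K|\B_L|$. Then for any $p\in B_\ell$ and any isometric identification $T_pN=\R^m$,
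\begin{align*}
\fint_{\B_L}\K_p(D^2v,D^2v)&\geq nm(1+k(p))\alpha^{2/m}-\varepsilon,\\
\fint_{\B_L}\Delta v&\geq m\alpha^{1/m}-\varepsilon.
\end{align*}
\end{lem}

\begin{proof}
Suppose that there are counterexamples with $L\to\infty$. We may assume that $p$, the identification and $\alpha$ converge. The limit of $\alpha$ is positive, since the left hand sides are non-negative. Replace $v(x)$ by $L^{-2}v(Lx)$ and rescale $\pi$ accordingly. After subtracting affine functions and translating in $y$, the functions $v$ are bounded in $W^{2,1}(\B_1)$. A subsequence converges in $W^{1,1}(\B_1)$ to a convex function $v_\infty$, and by convexity the gradients converge in $L^2_{loc}$.

Now $\int|y-\nabla v|^2d\pi\to0$, so $\nabla v_\infty$ pushes $dx$ forward to a measure which is at most $\alpha^{-1}dy$. Apply this to small balls about a point where $v_\infty$ is twice differentiable in the sense of Alexandrov. We get $\det D^2v_\infty\geq\alpha$ almost everywhere.

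For smooth $v$, the symmetries of the curvature tensor give
\[
\K_p(D^2v,D^2v)=\sum\partial_i\partial_k(R_{ijkl}\,\partial_jv\,\partial_lv).
\]
Hence these non-negative functions converge, as distributions, to a measure which depends only on $v_\infty$. The same measure is obtained from the mollifications of $v_\infty$, whose Hessians converge to $D^2v_\infty$ almost everywhere. By Fatou's lemma and \eqref{eq_k}, this measure is at least $nm(1+k(p))\alpha^{2/m}dx$. In the same way the limit of $\Delta v$ is at least $m\alpha^{1/m}dx$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_limit}]
\emph{Step 1. Reduction to small balls.} Put
\[
\mathfrak e=\sum_ya_y|Z_y|^2+G+\mu+\eta d_0+\eta\,\mathbf 1_{\{r\circ f\leq\ell+1\}}.
\]
We first check that $\int_M\mathfrak e$ is bounded independently of $t$. By \eqref{eq_II} with $w=1$, the integral of $\mu+\eta d_0^2$ is bounded. Then \eqref{eq_I} bounds the first two terms. The last two terms have bounded integral over $M_{\ell+2}$, and they are at most $\eta d_0^2$ where $d_0\geq1$. At the remaining points $r\circ f>\ell+1$. There $|V_y|\geq1$ for all $y$, and so $\eta d_0\leq\mu$ by \eqref{eq_bar}.

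Given $K$ and $\varepsilon$, take $L$ from Lemma \ref{lem_convex}. Denote by $\fint$ the average over the ball of radius $Lt^{-1/2}$ about a point $x_0\in M$, and let $s=s(x_0)=\fint\sigma$. Call $x_0$ \emph{good} if $s>0$ and $\fint\mathfrak e\leq Ks$. We {\bf claim} that for large $t$, at every good point,
\begin{equation}\label{eq_claim}
\begin{split}
4\fint G&\geq nm\fint\sum_ya_y(1+k(y))u_y\sigma_\Lambda^{2/m}-2\varepsilon s,\\
2\fint\mu&\geq m\fint\sigma\sigma_\Lambda^{1/m}-2\varepsilon s.
\end{split}
\end{equation}
Since $M$ has bounded geometry, integrating an average over $x_0$ recovers the integral of a non-negative function up to a factor $1+o(1)$. The integral of $s$ over the points which are not good is $O(1/K)$, and the integrands on the right of \eqref{eq_claim} are at most $C\sigma$. So the claim gives \eqref{eq_lowG} and \eqref{eq_lowmu} up to an error $O(\varepsilon+1/K)$, which proves the proposition.

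Suppose that the claim fails for a sequence of good points with $t\to\infty$. We pass to subsequences freely.

\emph{Step 2. Rescaling.} Multiply $g$ by $t$, and use normal coordinates and radial frames at $x_0$. The ball becomes $\B_L$, with a metric converging smoothly to the Euclidean one. In the rest of the proof, derivatives and integrals refer to the rescaled metric. Put
\[
q_y=\frac{a_yu_y}s,\quad \hat P_y=\frac{a_yP_y}s,\quad\hat V_y=\sqrt t\,V_y,\quad\hat\sigma=\frac\sigma s,\quad\hat\mu=\frac\mu s,\quad\kappa=\frac{\mathfrak e}{s\sqrt t}.
\]
Then $\hat\sigma=\sum q_y$ and $\hat\mu=\sum q_y|\hat V_y|^2$. We have $\fint\hat\sigma=1$ and $\fint\hat\mu\leq K$, and $\kappa\to0$ in $L^1$. The definition of $Z_y$ and \eqref{eq_bar} give
\begin{equation}\label{eq_resc}
\begin{gathered}
\nabla q_y=2q_yU^*\hat V_y+z_y,\qquad\nabla\hat P_y=2U^*\hat V_y\otimes\hat P_y+z_y',\\
\sum_y\frac{|z_y|^2+|z'_y|^2}{q_y}\leq C\kappa,\qquad\Big|\sum_yq_y\hat V_y\Big|\leq\kappa.
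\end{gathered}
\end{equation}
Here and below, terms with $q_y=0$ are omitted. It follows that $\nabla\hat\sigma\to0$ in $L^1$, and so $\hat\sigma\to1$ in $L^1$. If $s\to0$, the first terms on the right of \eqref{eq_claim} are $o(s)$, and \eqref{eq_claim} holds. So we may assume that $\min(s,\Lambda)\to\alpha>0$.

Next we locate the mass in $N$. Let $\phi$ be a component of $\sqrt t\log_o$, and let $\bar\phi=\sum q_y\phi(y)/\hat\sigma$. Since $|\phi(y)-\phi(f)|\leq|\hat V_y|$, we have $\sum q_y(\phi(y)-\bar\phi)^2\leq\hat\mu$. Hence
\[
\hat\sigma|\nabla\bar\phi|=\Big|\sum_y(\phi(y)-\bar\phi)\nabla q_y\Big|\leq C(\hat\mu+\kappa).
\]
Let $\phi_*$ be a median of $\bar\phi$, and let $A\geq1$. The functions $\hat\sigma\min\big((\bar\phi-\phi_*)_\pm/A,1\big)$ vanish on half of the ball, and their gradients have $L^1$ norm at most $C/A+o(1)$. By the Poincar\'e inequality, the integral of $\hat\sigma$ over $\{|\bar\phi-\phi_*|\geq A\}$ is at most $C/A+o(1)$.

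Combine this with Chebyshev's inequality for $\phi(y)-\bar\phi$, and recall that $\log_o$ is bi-Lipschitz on $B_\ell$. We obtain points $p_t\in B_\ell$ such that, with $\hat y=\sqrt t\log_{p_t}y\in\R^m$, the measures
\[
\pi^t_x\,dx,\qquad\pi_x^t=\sum_yq_y(x)\,\delta_{\hat y},
\]
on $\B_L\times\R^m$ are tight. We may assume that $p_t\to p$. We identify all tangent spaces of $N$ with $T_{p_t}N=\R^m$ by parallel transport along geodesics from $p_t$, using frames which converge at $p$.

For bounded $\phi$, the function $\pi^t_x(\phi)$ is bounded in $W^{1,1}(\B_L)$ by \eqref{eq_resc}. So we may assume that, for almost every $x$, we have $\kappa\to0$, $\hat\sigma\to1$, and $\pi^t_x\to\pi_x$ weakly, with $\pi_x$ a probability measure. Since $\int_Mu_y=1$, and the cells of the partition have diameter $o(t^{-1/2})$, the second marginal of $\pi=\pi_x\,dx$ is at most $\alpha^{-1}dy$.

\emph{Step 3. Pointwise limits.} Fix a point $x$ as above, and a subsequence along which $\hat\mu(x)$ is bounded. By Fatou's lemma such a subsequence exists for almost every $x$. Along it $\hat f=\sqrt t\log_{p_t}f(x)$ is bounded. Hence $\hat V_y=\hat y-\hat f+o(1)$ and $J(f,y)=1+o(1)$, uniformly for bounded $\hat y$. The terms with $|\hat V_y|\geq A$ contribute at most $\hat\mu/A$ to first moments. So $\pi_x$ has finite second moments, and by \eqref{eq_resc} $\hat f$ converges to the mean $b(x)$ of $\pi_x$. Put
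\[
\Gamma(x)=2\int(y-b)\otimes(y-b)\,d\pi_x(y).
\]
Then, for bounded continuous $\phi$,
\begin{equation}\label{eq_first}
\sum_yq_y\phi(\hat y)\hat V_y\to\int\phi(y)(y-b)\,d\pi_x(y).
\end{equation}

Divide \eqref{eq_dbar} by $ts$. Since $d(f(x),B_\ell)\to0$, the terms which contain $\eta$ have coefficients $O(\kappa)$. By \eqref{eq_HJ}, $\sum q_yH(f,y)=\hat\sigma+O(\hat\mu/t)$. Together with \eqref{eq_resc} this gives
\begin{equation}\label{eq_stein}
S=2\sum_yq_y\hat V_y\otimes\hat V_y+o(1)\geq\Gamma-o(1).
\end{equation}
In particular $S$ is bounded. In \eqref{eq_G1} keep only the terms with $|\hat V_y|\leq A$, apply \eqref{eq_jacobi} and \eqref{eq_stein}, and then let $A\to\infty$. By the monotonicity of $\K$,
\begin{equation}\label{eq_pointwise}
\liminf\frac{4G}s\geq\K_p(\Gamma,\Gamma),\qquad\text{and also}\qquad\liminf2\hat\mu\geq\tr\Gamma.
\end{equation}

Finally, $Q=J(f,y)\hat P_y$ satisfies $\|Q\|\leq q_y$, and therefore
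\[
\la q_yU-Q,SU\ra\geq\lambda_{\min}(S)\frac{|Q-q_yU|^2}{2q_y}.
\]
Since $G/(ts)\leq\kappa$, it follows from \eqref{eq_G2} and \eqref{eq_stein} that
\begin{equation}\label{eq_align}
\sum_y\frac{|\hat P_y-q_yU|^2}{q_y}\to0\qquad\text{if }\Gamma(x)>0.
\end{equation}

Because $\hat\mu$ is bounded in $L^1$, the statements \eqref{eq_first}--\eqref{eq_align} hold in measure along the whole sequence. In particular $\fint\tr\Gamma\leq2K$. The left hand sides of \eqref{eq_first} and \eqref{eq_align} are at most $C\sqrt{\hat\sigma\hat\mu}$ and $C\hat\sigma$, which are uniformly integrable. So these two limits hold in $L^1$.

\emph{Step 4. The limit is given by a convex function.} Let $\bar U$ be a weak limit of $U$. By \eqref{eq_resc} and \eqref{eq_first}, for bounded continuous $\phi$,
\begin{equation}\label{eq_limitpde}
\nabla\pi_x(\phi)=2\bar U^*\int\phi(y)(y-b)\,d\pi_x(y).
\end{equation}
Thus $|\nabla\pi_x(\phi)|\leq\sup|\phi|\sqrt{2\tr\Gamma}$, and the last factor is in $L^2$. Apply the Poincar\'e inequality on dyadic balls to a countable dense set of $\phi\in C_c(\R^m)$. It shows that, at almost every $x$, the total variation distance from $\pi_x$ to its average over the ball of radius $\delta$ is $O(\delta)$. These averages are absolutely continuous, by the bound on the second marginal of $\pi$. Hence $\pi_x$ is absolutely continuous, and $\Gamma>0$ almost everywhere.

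Now \eqref{eq_align} applies on all of $\B_L$. It shows that $\sum\hat P_y-U\to0$ in $L^1$. By \eqref{eq_resc},
\[
\Big|\nabla\sum_y\hat P_y\Big|\leq2\hat\mu^{1/2}\Big(\sum_y\frac{|\hat P_y-q_yU|^2}{q_y}\Big)^{1/2}+C\kappa+C\sqrt{\hat\sigma\kappa},
\]
which also tends to zero in $L^1$. Therefore $\bar U$ is a constant orthogonal matrix. After rotating $\B_L$, we may take $\bar U=1$.

If $\phi$ is a truncated coordinate function, then \eqref{eq_limitpde} gives $|\nabla\pi_x(\phi)|\leq\tr\Gamma$. Removing the truncation and using the Poincar\'e inequality, we get $b\in L^1$. For $0\leq\phi\in C_c(\R^m)$, the function $F(x)=\int e^{-2x\cdot y}\phi(y)\,d\pi_x$ satisfies $\nabla F=-2bF$. By considering $\log(F+\delta)$ as $\delta\to0$, we see that either $F=0$, or $\log F\in W^{1,1}$ with gradient $-2b$. Hence $b=\nabla v$ for some function $v$, and
\[
\pi_x=e^{2x\cdot y-2v(x)}\nu(dy)
\]
for a measure $\nu$ which does not depend on $x$. So $v=\frac12\log\int e^{2x\cdot y}d\nu$. This function is smooth and convex on $\B_L$, and $D^2v=\Gamma$.

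\emph{Step 5. Conclusion.} The pair $(v,\pi)$ satisfies the hypotheses of Lemma \ref{lem_convex}. By \eqref{eq_pointwise} and Fatou's lemma,
\[
\liminf\frac4s\fint G\geq nm(1+k(p))\alpha^{2/m}-\varepsilon,\qquad\liminf\frac2s\fint\mu\geq m\alpha^{1/m}-\varepsilon.
\]
On the other hand, $\hat\sigma\to1$ in $L^1$ and the measures $\pi^t_x\,dx$ are tight. So the first terms on the right of \eqref{eq_claim}, divided by $s$, converge to $nm(1+k(p))\alpha^{2/m}$ and $m\alpha^{1/m}$. Thus \eqref{eq_claim} holds for large $t$, a contradiction. This proves the {\bf claim} and the proposition.
\end{proof}

\section{Volume Comparison with a Hadamard Manifold}\label{sec_comparison}

We first explain how the Einstein condition gives \eqref{eq_k}. For a metric $h$ write $E(h)=\Ric_h+nh$.

\begin{lem}\label{lem_alg}
If $E(h)=0$ at $p$, then \eqref{eq_k} holds at $p$ with $k(p)=0$. If the sectional curvature at $p$ is at most $-\frac12$ and $|E(h)|$ is small, then it holds with $nm(1+k)=-R_h-C|E(h)|^2$, where $C$ depends only on $m$.
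\end{lem}

\begin{proof}
It is enough to take $A=\mathrm{diag}(e^{v_i})$ with $\sum v_i=0$. Then $\K_p(A,A)=\sum_{i\neq j}|R_{ijij}|e^{v_i+v_j}$. Since $e^z\geq1+z+\frac14\min(z^2,|z|)$, we get
\[
\K_p(A,A)\geq-R_h-2\sum_iE_{ii}v_i+\frac14\sum_{i\neq j}|R_{ijij}|\min\big(|v_i+v_j|^2,|v_i+v_j|\big).
\]
This proves the first statement. In the second case the last sum is at least $c\min(|v|^2,|v|)$, because $m\geq3$. It absorbs the linear term up to $C|E|^2$.
\end{proof}

\begin{thm}\label{thm_comparison}
There are constants $c_m,C_m>0$, depending only on $m$, with the following property. Let $M$ and $N$ be as in Section \ref{sec_modes}. Let $j$ on $M$ and $k$ on $N$ be continuous square integrable functions with $|j|,|k|\leq c_m$. Assume that $R_g\geq-nm(1+j)$ and that \eqref{eq_k} holds. Then
\begin{equation}\label{eq_comparison}
\begin{split}
\liminf_{\ell\to\infty}\Big[\frac2m\big(|M_\ell|-|B_\ell|\big)&+\int_{M_\ell}j-\int_{B_\ell}k\Big]\\
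&\geq-C_m\Big(\int_Mj^2+\int_Nk^2\Big).
\end{split}
\end{equation}
In particular, if $\Ric_h=-nh$ and $R_g\geq-n(n+1)$, then $|M_\ell|\geq|B_\ell|$ for $\ell>r_0$.
\end{thm}

\begin{proof}
In this proof $C$ is independent of $\ell$ and $t$, and $o(1)$ refers to $t\to\infty$ with $\ell$ fixed and large. Choose $c_1\geq1$ so that the balls and spheres of radius $\ell$ about $o$ have measure at most $Ce^{c_1\ell}$. Let
\[
\eta=\eta_0e^{\beta(r)},\qquad\eta_0=\ell^{-1/2}.
\]
Here $\beta$ is non-decreasing with $\beta'\leq C$, vanishes for $r\leq\ell/2$, and equals $16c_1(r-\ell/2)$ for $r\geq\ell/2+1$. The main work is to show that the right hand side of \eqref{eq_I} is small.

\emph{Step 1. The region which carries the mass.} By \eqref{eq_II} with $w=1$,
\begin{equation}\label{eq_crude}
\int_M(\mu+\eta d_0^2)\leq Ce^{c_1\ell}.
\end{equation}
Let $\Omega=M_\ell\cup\{r\circ f\leq\ell+t^{-1/4}\}$. Outside $\Omega$ we have $|V_y|\geq t^{-1/4}$ for all $y$, so $\int_{M\setminus\Omega}\sigma=o(1)$. Put $\delta=e^{-2c_1\ell}$. For large $t$ we have $d_0\geq\delta$ on $\Omega\setminus M_{\ell+2\delta}$, and $\eta\geq e^{6c_1\ell}$ there. By \eqref{eq_crude},
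\begin{equation}\label{eq_Omega}
|\Omega\setminus M_\ell|\leq C\delta e^{c_1\ell}+C\delta^{-2}e^{-5c_1\ell}\leq Ce^{-c_1\ell}.
\end{equation}

For $\theta\in\{\frac1m,\frac2m\}$ and $\Lambda\geq4^m$, we shall use the elementary inequality
\begin{equation}\label{eq_F}
F_\theta:=\sigma(\sigma_\Lambda^\theta-1)-\theta(\sigma-1)\geq c\,\frac{(\sigma-1)^2}{1+\sigma},\qquad c=c(m)>0.
\end{equation}
Also $F_\theta\geq\sigma(\sigma_\Lambda^\theta-2)$.

\emph{Step 2. A bound independent of $\ell$.} Take $\Lambda=\ell^{1/4}$. The sum of the singular values of $df_0$ is $m$ outside $M_{r_0}$, and it is bounded on $M_{r_0}$. So \eqref{eq_II} and \eqref{eq_lowmu} with $w=1$ give
\[
m\int_\Omega F_{1/m}+|B_\ell|-|\Omega|+2\int_M\eta d_0^2\leq C\int_{M_{r_0}}\sigma+o(1).
\]
Since $|M_\ell|-|B_\ell|$ does not depend on $\ell$, \eqref{eq_Omega} shows that $|\Omega|-|B_\ell|\leq C$. For large $\Lambda$ we have $C\sigma\leq F_{1/m}+C'$, with $C'$ independent of $\Lambda$. Hence $\int_\Omega F_{1/m}+\int_M\eta d_0^2\leq C$ for large $t$. In particular
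\begin{equation}\label{eq_uniform}
\int_M\eta d_0^2\leq C,\qquad\int_{\{\sigma>\Lambda\}}\sigma\leq C\Lambda^{-1/m}.
\end{equation}

\emph{Step 3. Smallness far from $o$.} Let $w=\omega(r/\ell)^2$, regarded as a function on $N$ and on $M$. Here $0\leq\omega\leq1$ is smooth, vanishes on $[0,\frac14]$, and equals $1$ on $[\frac12,\infty)$. The Hessian of $r$ is bounded for $r\geq1$, so $|\nabla w|$, $|\nabla^2w|$ and $|\nabla w|^2/w$ are at most $C/\ell$. We assert that, with $d=d(f_0(x),y)$,
\begin{equation}\label{eq_w}
\big\la P_y,d(w\log_yf_0)\big\ra\leq u_y\Big((m+1)w(x)-w(y)+C\min(d^2/\ell,1)\Big).
\end{equation}
If $w(x)=0$, the left hand side vanishes and \eqref{eq_w} follows from Taylor's formula. Otherwise identify $x$ with $f_0(x)$, and write $P_y=u_yQ$ and $J=J(y,x)$. By \eqref{eq_HJ}, the left hand side is $u_y$ times
\begin{align*}
&w\la Q,J\ra+\la(Q-J)\nabla w,\log_yx\ra-\la\nabla w,\log_xy\ra\\
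&\qquad\leq mw-\frac w2|Q-J|^2+|Q-J||\nabla w|\,d+w(x)-w(y)+\frac{Cd^2}\ell\\
&\qquad\leq(m+1)w(x)-w(y)+\frac{Cd^2}\ell.
\end{align*}
The same quantity is also at most $m+|\nabla w|d$. This is bounded, because $d\leq2\ell$ on the support of $\nabla w$. This proves \eqref{eq_w}.

Insert \eqref{eq_w} and \eqref{eq_lowmu} in \eqref{eq_II}. By \eqref{eq_F}, $(m+1)\sigma-m\sigma\sigma_\Lambda^{1/m}\leq1$, and we use this on $\Omega$. We also have $\int_Mu_y=1$, $d\leq d_0+|V_y|$, and $\int_M\mu/t=o(1)$. Therefore
\[
2\int_Mw\eta d_0^2\leq\int_\Omega w-\int_{B_\ell}w+C\int_M\sigma\min(d_0^2/\ell,1)+o(1).
\]
Since $\int_{M_\ell}w=\int_{B_\ell}w$, it follows from \eqref{eq_Omega} and \eqref{eq_uniform} that the right hand side is at most
\[
C\Big(e^{-c_1\ell}+\frac{\Lambda}{\eta_0\ell}+\Lambda^{-1/m}\Big)+o(1).
\]
Now $|\nabla\eta|^2/\eta\leq Cw\eta$. By \eqref{eq_uniform}, the last term of \eqref{eq_I} is at most $C\sqrt{\eta_0}$. Thus \eqref{eq_I} gives
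\begin{equation}\label{eq_small}
4\int_MG\leq nm\int_M(1+j)\sigma+C\ell^{-1/(4m)}+o(1).
\end{equation}

\emph{Step 4. Conclusion.} We now apply \eqref{eq_lowG} with $\Lambda=4^m$, and put $\theta=\frac2m$. Combined with \eqref{eq_small}, it gives
\begin{multline*}
\int_\Omega\Big(F_\theta+\sum_ya_yk(y)u_y(\sigma_\Lambda^\theta-1)-j(\sigma-1)\Big)\\
\leq\theta\big(|\Omega|-|B_\ell|\big)+\int_\Omega j-\int_{B_\ell}k+C\ell^{-1/(4m)}+o(1).
\end{multline*}
By \eqref{eq_F}, both $\sigma(\sigma_\Lambda^\theta-1)^2$ and $\sigma\mathbf 1_{\{\sigma\geq2\}}$ are bounded by a dimensional constant times $F_\theta$. The Cauchy--Schwarz inequality then gives, if $c_m$ is small,
\begin{align*}
\Big|\sum_ya_yk(y)u_y(\sigma_\Lambda^\theta-1)\Big|&\leq\tfrac12F_\theta+C_m\sum_ya_yk(y)^2u_y,\\
|j(\sigma-1)|&\leq\tfrac12F_\theta+C_mj^2.
\end{align*}
So the left hand side above is at least $-C_m(\int j^2+\int k^2)-o(1)$. Using \eqref{eq_Omega}, and letting first $t\to\infty$ and then $\ell\to\infty$, we obtain \eqref{eq_comparison}. The last statement is the case $j=k=0$, by Lemma \ref{lem_alg}.
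\end{proof}

\section{Uniqueness of the Conformally Compact Einstein Metric}\label{sec_unique}

\begin{defn}\label{defn_cce}
Let $M$ be the interior of a connected compact $(n+1)$-manifold with boundary, and let $\rho$ be a defining function of the boundary. A metric $g$ on $M$ is conformally compact Einstein if $\Ric_g=-ng$ and $\rho^2g$ extends to a $C^2$ metric on $\overline M$. Its conformal infinity is the conformal class of the restriction of $\rho^2g$ to $\partial M$. We always assume that this class contains a smooth metric $\hat g$.
\end{defn}

We recall three known facts. Below, $O(\rho^a)$ refers to bounds which persist under differentiation by $\rho\partial_\rho$ and by vector fields on the boundary. Tensors on the boundary are measured with $\hat g$, and tensors on $M$ with $g$.

\begin{enumerate}
\item By \cite{CDLS}, a collar of the boundary can be chosen in which $g=\rho^{-2}(d\rho^2+\gamma_\rho)$ and
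\[
\gamma_\rho=T[\hat g]+\rho^n\log\rho\,\tilde g+\rho^ng^{(n)}+O(\rho^{n+1/2}).
\]
Here $T[\hat g]=\hat g+\sum_{0<2i<n}\rho^{2i}g^{(2i)}$. The polynomial $T[\hat g]$, the tensor $\tilde g$ and the trace of $g^{(n)}$ are given by local formulas in $\hat g$.
\item For every smooth metric $\hat g$, the metric $\rho^{-2}(d\rho^2+T[\hat g])$ satisfies $E=O(\rho^n)$, see \cite{FG}.
\item Two conformally compact Einstein metrics with the same $\hat g$ and the same $g^{(n)}$ are isometric near the boundary, by a map which induces the identity on the boundary \cite{Bi2}.
\end{enumerate}

\begin{lem}\label{lem_cover}
Let $(M,g)$ be conformally compact Einstein with boundary $S^n$, $n\geq3$. Then any covering of $M$ by a Hadamard manifold is one-sheeted. In particular, if $g$ is non-positively curved, then $M$ is diffeomorphic to $\R^{n+1}$ and is spin.
\end{lem}

\begin{proof}
The collar of $M$ is simply connected. So its preimage is a disjoint union of copies of it, one for each sheet. Each copy is unbounded and has compact boundary. But a Hadamard manifold of dimension at least two has only one end.
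\end{proof}

Let $(N,g_0)$ and $(M,g)$ be as in Theorem \ref{thm_volume}, and identify their collars $\{\rho<\rho_0\}$. We take $\rho_0$ so small that the sectional curvature of $g_0$ is at most $-\frac34$ on the collar. By (1),
\begin{equation}\label{eq_diff}
g-g_0=\rho^{-2}\big(\rho^n\tau+O(\rho^{n+1/2})\big),\qquad\tau=g^{(n)}-g_0^{(n)},
\end{equation}
where $\tr_{\hat g}\tau=0$. Hence the two volume forms differ by $O(\rho^{-1/2})\,d\rho\,dv_{\hat g}$, and the limit \eqref{eq_relvol} exists.

\begin{prop}\label{prop_variation}
There is a constant $C$ such that, for all small $s\in\R$,
\[
2n\big(\mathcal V(g)-\mathcal V(g_0)\big)-\frac{ns}2\int_{S^n}|\tau|^2dv_{\hat g}\geq-Cs^2.
\]
\end{prop}

\begin{proof}
Let $\chi(\rho)$ be a cutoff function which is supported in the collar and equals $1$ near $\rho=0$. Let $\varphi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
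\[
b_s=\chi\rho^{-2}\big(T[\hat g+s\tau]-T[\hat g]\big),\qquad h_s=g_0+b_s\ \text{ on }N.
\]
For small $\varepsilon$, define a metric $g_{\varepsilon,s}$ on $M$ which equals $g$ outside the collar, and on the collar is
\[
g_{\varepsilon,s}=h_s+\varphi(\rho/\varepsilon)(g-g_0).
\]
For small $s$, the metric $h_s$ has sectional curvature at most $-\frac12$ on the collar and equals $g_0$ elsewhere. By Lemma \ref{lem_cover}, $(N,h_s)$ is a Hadamard manifold. Its curvature and the derivatives of its curvature are bounded, and it agrees with $g_{\varepsilon,s}$ on $\{\rho<\varepsilon\}$.

By (1) and (2), the tensors $E(h_s)$ and $E(g_{\varepsilon,s})$, together with their first two derivatives in $s$, are $O(\rho^{n-1/2})$ uniformly in $\varepsilon$. We have $E(h_0)=0$, and $E(g_{\varepsilon,0})$ is supported in $\{\varepsilon\leq\rho\leq2\varepsilon\}$. To compute it there, write $\vartheta=\rho\partial_\rho$. On a trace-free tangential tensor $v(\rho)\rho^{-2}\tau$, the leading part of the linearization of $E$ is $-\frac12(\vartheta^2v-n\vartheta v)\rho^{-2}\tau$. So \eqref{eq_diff} gives, with $\varphi=\varphi(\rho/\varepsilon)$,
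\begin{equation}\label{eq_E}
E(g_{\varepsilon,0})=-\tfrac12(\vartheta^2\varphi+n\vartheta\varphi)\rho^{n-2}\tau+O(\varepsilon^{n+1/2}).
\end{equation}
The volume form is comparable to $\rho^{-n-1}d\rho\,dv_{\hat g}$. Hence $E(h_s)$ and $E(g_{\varepsilon,s})$ are uniformly small, and the squares of their $L^2$ norms are at most $C(s^2+\varepsilon^n)$.

Apply Theorem \ref{thm_comparison} to $g_{\varepsilon,s}$ and $h_s$. We take $j$ with $R_{g_{\varepsilon,s}}=-nm(1+j)$, and $k$ given by Lemma \ref{lem_alg}. After multiplying by $nm$, we obtain
\begin{equation}\label{eq_D}
\mathcal D_\varepsilon(s):=\mathcal S(h_s)-\mathcal S(g_{\varepsilon,s})\geq-C(s^2+\varepsilon^n),
\end{equation}
where
\[
\mathcal S=\int_{\{\rho>\varepsilon/2\}}\big(R+n(n-1)\big)\,dv.
\]
By \eqref{eq_diff} and the trace of \eqref{eq_E}, $\mathcal D_\varepsilon(0)\to2n(\mathcal V(g)-\mathcal V(g_0))$ as $\varepsilon\to0$.

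The first variation of $\mathcal S$ in a direction $b$ is $-\int\la\mathcal E,b\ra\,dv$ plus a boundary term, where $\mathcal E(g')=E(g')-\frac12(\tr E(g'))g'$. The boundary terms of $h_s$ and $g_{\varepsilon,s}$ cancel. Near $\rho=0$ we have $\partial_sb_s|_{s=0}=\rho^{-2}(\tau+O(\rho^2))$. So \eqref{eq_E} gives
\begin{align*}
\lim_{\varepsilon\to0}\mathcal D_\varepsilon'(0)&=-\frac12\int_0^\infty(\vartheta^2\varphi+n\vartheta\varphi)\frac{d\rho}\rho\int_{S^n}|\tau|^2dv_{\hat g}\\
&=-\frac n2\int_{S^n}|\tau|^2dv_{\hat g}.
\end{align*}

It remains to bound $\mathcal D''_\varepsilon$ uniformly in $\varepsilon$. Let $\tilde\chi$ be a cutoff function which is supported in the collar and equals $1$ near the support of $\chi$. Put $\xi=\tilde\chi\varphi(\rho/\varepsilon)(g-g_0)$, a compactly supported tensor on $N$. Up to a constant independent of $s$, $\mathcal D_\varepsilon(s)$ equals
\[
\mathcal S(h_s)-\mathcal S(h_s+\xi)=\int_0^1\!\!\int_N\la\mathcal E(h_s+\lambda\xi),\xi\ra\,dv\,d\lambda,
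\]
where the inner product and the volume form are those of $h_s+\lambda\xi$. The integrand and its first two derivatives in $s$ are $O(\rho^{2n-1/2})$, which is integrable. So $|\mathcal D''_\varepsilon|\leq C$. The proposition follows from Taylor's formula and \eqref{eq_D}, on letting $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_volume}]
The inequality is Proposition \ref{prop_variation} with $s=0$. If equality holds, then taking $s>0$ small shows that $\tau=0$. By (3) there is an isometry from a collar of $N$ to a collar of $M$ which induces the identity on $S^n$. Einstein metrics are real analytic, $N$ is simply connected, and $M$ is complete. So this isometry extends to a local isometry $N\to M$, see \cite[Chapter VI, \S6]{KN}. The extension is a covering map, and it is one-sheeted by Lemma \ref{lem_cover}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
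Both manifolds are spin by Lemma \ref{lem_cover}. So Theorem \ref{thm_volume} applies in both directions, and we are in its equality case. For the last statement, compare the manifold with itself, identifying the two boundaries by the given conformal transformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_selfdual}]
For an oriented conformally compact Einstein $4$-manifold we have, by \cite{An1} and \cite{Hi2},
\begin{align*}
\int_M\big(|W^+|^2+|W^-|^2\big)+6\mathcal V(g)&=8\pi^2\chi(M),\\
\int_M\big(|W^+|^2-|W^-|^2\big)&=12\pi^2\big(\sign(M)+\eta(\hat g)\big),
\end{align*}
where $\eta(\hat g)$ is the eta invariant of the boundary. Add these identities, and subtract the corresponding sum for $N$, which is contractible and has $W^+=0$. This gives
\[
2\int_M|W^+|^2+6\big(\mathcal V(g)-\mathcal V(g_0)\big)=4\pi^2\big(2\chi(M)+3\sign(M)-2\big).
\]
By Theorem \ref{thm_volume}, the left hand side is positive unless the two manifolds are isometric. For the ball the right hand side is zero.

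It remains to check the curvature of Pedersen's metric (compare \cite{CS}). Normalize the $\sigma_i$ so that $\sum\sigma_i^2$ is the unit round metric, and let $4a^2=\lambda_1/\lambda_2$, $a>0$. The metric is half conformally flat \cite{Pe}, and on $\{z\geq a\}$ it is
\[
\frac{dz^2}F+16a^2F\sigma_1^2+4(z^2-a^2)(\sigma_2^2+\sigma_3^2),
\]
where $F=\frac{z-a}{z+a}\big((z+a)^2+1-4a^2\big)$. The sectional curvature of the plane dual to $\sigma_2\wedge\sigma_3$ is
\[
\frac1{z^2-a^2}-\frac{F\,(z^2+3a^2)}{(z^2-a^2)^2}=-1+\omega,\qquad\omega=\frac{2a(1-4a^2)}{(z+a)^3}.
\]
By the rotational symmetry in $\sigma_2,\sigma_3$, the other half of the Weyl tensor has eigenvalues $2\omega,-\omega,-\omega$. So all sectional curvatures lie between $-1+\omega$ and $-1-\frac\omega2$. The function $\omega$ takes values between $0$ and $\frac{\lambda_2}{\lambda_1}-1$, and it equals the latter at $z=a$. Hence the metric is non-positively curved exactly when $\frac{\lambda_1}{\lambda_2}\geq\frac12$.
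\end{proof}

\end{document}
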